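\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\F}{\mathbb F}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fM}{\mathfrak M}
\newcommand{\rhobar}{{\overline\rho}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
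\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ind}{Ind}

\title[Local models and irreducibility for reductive groups]{Local models and irreducibility of potentially crystalline deformation rings for reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct algebraic local models for tamely potentially crystalline deformation rings with values in a possibly disconnected reductive group, such as the $L$-group of a tamely ramified group. Neither the Hodge type nor the inertial type has to be regular. The two are subject to one explicit inequality. For regular Hodge types we prove that the models are unibranch at the points attached to tame residual representations, and we deduce a sharp bound on the number of irreducible components. For example, over a $p$-adic field with ramification index $e$, the crystalline deformation ring of a tame $\GL_n$-valued representation in regular weights in $[0,h]$ is a domain or zero whenever $eh<p-1$.
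\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper describes tamely potentially crystalline deformation rings in terms of degenerations of flag varieties, and uses the description to find their irreducible components. The arguments are local. They treat general reductive groups, ramified base fields, and inertial types ranging from the trivial type to the generic ones, all in the same way.

\subsection{Motivation}

In the Taylor--Wiles--Kisin method, automorphy propagates along the irreducible components of local deformation rings. These components are hard to determine once the weights are neither minuscule nor in the Fontaine--Laffaille setting. For $\GL_n$ over an unramified extension of $\Qp$, Le, Le Hung, Levin and Morra \cite[Theorem 7.3.2]{LLHLM} found projective varieties which model tamely potentially crystalline deformation rings. They showed that the rings attached to tame residual representations are domains. Their theorem assumes that the weights are regular, and that the parameters of the inertial type avoid the zeros modulo $p$ of an inexplicit polynomial. The proof uses Elkik approximation, a spreading out argument, and automorphic forms. Lee \cite{Lee} extended it to $\mathrm{GSp}_4$.

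For general groups, integral descriptions are available for minuscule weights \cite{Levin} and in the Fontaine--Laffaille range \cite{BL}. Moduli of Breuil--Kisin modules with descent data for reductive groups are studied in \cite{Hjelle}. The other results closest to ours concern special fibers. Feng and Le Hung \cite{FLH} compute their cycles for unramified groups and generic types. Bartlett \cite{Bar23} and Pham--Yin \cite{PY} compare special fibers of crystalline spaces over ramified fields with degenerations of products of flag varieties, in a somewhat wider range of weights than ours. Comparisons modulo $p$ suffice for Breuil--M\'ezard identities, but they do not determine the components in characteristic zero.

\subsection{Main results}

Let $E/\Qp$ be a sufficiently large finite extension, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. Let $H=G\rtimes\Gamma$, where $G$ is a split connected reductive group over $\cO$ and $\Gamma$ is a finite group. We consider representations $\rhobar:G_{\Qp}\to H(\F)$. By Shapiro's lemma this covers other base fields as well. For a cocharacter $\lambda$ of $G$ and a tame inertial type $\tau:I_{\Qp}\to H(\cO)$, let $R_\rhobar^{\lambda,\tau}$ be the framed potentially crystalline deformation ring of type $(\lambda,\tau)$.

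The characters of tame inertia are the $\omega^r$ with $r\in\Z_{(p)}/\Z$, where $\omega^{1/e}(\sigma)=\sigma(p^{1/e})/p^{1/e}$. Let $\delta(\tau)$ be the least distance from $\Z$ of a number $r\notin\Z$ such that $\omega^r$ occurs in $\Ad\circ\,\tau$. Put $\delta(\tau)=1$ if there is no such $r$. Fix an integer $h\ge1$ with $\langle\alpha,\lambda\rangle\le h$ for all roots $\alpha$. Our genericity condition is
\begin{equation}\label{eq:gen}
h<(p-1)\,\delta(\tau).\tag{$*$}
\end{equation}
It forces $p$ to be odd. Let $c$ be the order of the torsion subgroup of the coinvariants $\pi_1(G)_{I_{\Qp}}$, where inertia acts through $\tau$.

The local model $M(\lambda,\tau)$ is the closure of the flag variety of type $\lambda$ in a twisted affine Grassmannian over $\cO$ (Definition \ref{defn:model}).

\begin{thm}[Theorem \ref{thm:main}]\label{thm:A}
Assume \eqref{eq:gen} and $p\nmid\#\pi_1(G^{\mathrm{ad}})$. Let $\rhobar$ be arbitrary. After enlarging $E$, the scheme $\Spec R_\rhobar^{\lambda,\tau}$ is a union of at most $c$ closed subschemes $\Spec R_\xi$ with disjoint generic fibers. For each of them there are a point $x\in M(\lambda,\tau)(\F)$ and an isomorphism
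\[
R_\xi[\![t_1,\dots,t_a]\!]\cong\widehat\cO_{M(\lambda,\tau),x}[\![t_1,\dots,t_{a+\dim G}]\!],\qquad a=\dim Z_G(\tau).
\]
\end{thm}

\begin{thm}[Theorem \ref{thm:main}]\label{thm:B}
Assume \eqref{eq:gen}. If $\lambda$ is regular and $\rhobar$ is tame, then each $R_\xi$ is a domain. Hence $R_\rhobar^{\lambda,\tau}$ has at most $c$ minimal primes. It is a domain or zero if $\pi_1(G)_{I_{\Qp}}$ is torsion-free.
\end{thm}

\begin{cor}\label{cor:C}
Let $K/\Qp$ be a finite extension with ramification index $e_K$, and suppose that $G^{\mathrm{der}}$ is simply connected. Let $\rhobar:G_K\to G(\F)$ be tame. Let $\lambda=(\lambda_\iota)_{\iota:K\to E}$ be a regular Hodge type with $\langle\alpha,\lambda_\iota\rangle\le h$ for all $\alpha$ and $\iota$. Then $R_\rhobar^{\lambda,\tau}$ is a domain or zero whenever $K/\Qp$ and $\tau$ are tame and the induced type satisfies \eqref{eq:gen}. This holds in each of the following cases:
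\begin{enumerate}
\item $\tau$ is trivial and $e_Kh<p-1$;
\item $G=\GL_n$, $e_K=1$, and $\tau$ is $(h+1)$-generic in the sense of \cite{LLHLM}.
\end{enumerate}
\end{cor}

We have not been able to remove the regularity assumption from Theorem \ref{thm:B}. For irregular weights we prove the following weaker statement.

\begin{thm}\label{thm:D}
Let $H$, a homomorphism $\tau:\mu_e\to H$ and an arbitrary cocharacter $\lambda$ be defined over $\cO_F[1/N]$ for a number field $F$. For all but finitely many primes of $F$, the conclusion of Theorem \ref{thm:B} holds for the type $(\lambda,\tau\circ\omega^{1/e})$ and every tame $\rhobar$.
\end{thm}

\subsection{The genericity condition}

For the trivial type over a field $K$, condition \eqref{eq:gen} reads $e_Kh<p-1$. If $K$ is unramified, the model is then a product of flag varieties, and Theorem \ref{thm:A} recovers the formal smoothness proved in \cite{BL}. For a regular type, \eqref{eq:gen} is a depth condition in the lowest alcove. Corollary \ref{cor:C}(2) thus confirms, with an explicit bound, the expectation in the introduction of \cite{LLHLM} that such a condition suffices. Types whose centralizer is any intermediate reductive subgroup are also allowed.

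\begin{rmk}
Apart from regularity, the hypotheses of Theorem \ref{thm:B} are known to be needed.
\begin{enumerate}
\item The theorem fails for $\GL_2$ when equality holds in \eqref{eq:gen} (Appendix \ref{app}).
\item For $\mathrm{PGL}_2$ one has $c=2$, and two components do occur (Appendix \ref{app}).
\item The theorem fails for some wildly ramified $\rhobar$, by \cite[Appendix B]{LLHLM}.
\end{enumerate}
\end{rmk}

\subsection{Local models and the unibranch property}

As in \cite[\S3]{LLHLM}, we place $M(\lambda,\tau)$ in a family in which $p$ is replaced by a variable. Near the relevant points this family is a cone, and its fiber where the variable equals $1$ is an open subset $V$ of a flag variety over $\cO$. In \cite{LLHLM} the cone structure gives the unibranch property in equal characteristic, which is then spread out. We argue directly in mixed characteristic. A dimension bound provides a finite homogeneous map from the cone to an affine space. This map allows us to embed the completed local ring of $M(\lambda,\tau)$ into the $p$-adic completion of $\cO(V)$, which is a domain. The dimension bound extends the computation in \cite[Theorem 4.2.4]{LLHLM} and its ramified analogue in \cite{Bar23}.

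The comparison with Galois representations goes through Breuil--Kisin modules. The estimates in \S\ref{sec:residual} and \S\ref{sec:defs} adapt those of \cite[\S5]{LLHLM} to general groups. In place of Elkik's theorem, we construct an automorphism of the deformation space of Breuil--Kisin modules which carries the crystalline locus onto the model. The idea of correcting a Frobenius matrix by an integral gauge transformation congruent to $1$ is taken from \cite{Bar23}, where it is applied one point at a time to study the special fiber. Finally, we need no hypothesis about the cyclotomic character occurring in $\ad\rhobar$. We use instead a rigidity lemma in the spirit of Ozeki's full faithfulness theorems \cite{Ozeki}. For crystalline representations, the lattice stability which follows from it is close to a result of \cite{PY}.

\subsection{Outline of the paper}

Section \ref{sec:geom} defines the models and proves the unibranch property. Section \ref{sec:BK} studies Breuil--Kisin modules with $H$-structure. Section \ref{sec:mon} treats the monodromy condition and the full Galois action, and proves the main theorems. Appendix \ref{app} contains two examples.

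\subsection{Notation}\label{sec:not}

We regard $E$ as a subfield of $\overline\Q_p$. The symbols $E',\cO',\F'$ refer to a variable finite extension of $E$. A representation is \emph{tame} if it is trivial on wild inertia. All functors are covariant, and the cyclotomic character has Hodge--Tate weight $-1$. Our conventions therefore differ from those of \cite{LLHLM} by a duality.

The Hodge type and the inertial type of an $H$-valued representation are $G(\overline\Q_p)$-conjugacy classes, computed at the inclusion $E\subset\overline\Q_p$ (cf.\ \cite{BG}). The ring $R_\rhobar^{\lambda,\tau}$ is the quotient of the universal lifting ring by the intersection of the kernels of its $\overline\Z_p$-points which are potentially crystalline of type $(\lambda,\tau)$.

Fix $e$ prime to $p$ such that $\tau$ factors through $\omega^{1/e}$, and view $\tau$ as a homomorphism $\mu_e\to H$. Fix $\pi$ with $\pi^e=-p$, and assume that $E$ contains $L=\Qp(\mu_e,\pi)$. We write $\fg=\operatorname{Lie}G$, $G_0=Z_G(\tau)$ and $\delta=\delta(\tau)$. The group $G_0$ is smooth, with reductive identity component.

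From now on we assume \eqref{eq:gen} and $p\nmid\#\pi_1(G^{\mathrm{ad}})$. If $\lambda$ is regular, the second condition is automatic, since $p>h+1$ then exceeds the Coxeter number of every simple factor. We also assume that $\tau^p$ is $H(\overline\Q_p)$-conjugate to $\tau$, as otherwise there are no representations of type $\tau$.

\section{The local models}\label{sec:geom}

\subsection{Twisted loop groups}

Let $u$ be a variable, and put $v=u^e$ and $\partial=v\,d/dv$. Valuations and pole orders at $u=0$ are normalized so that $v$ has valuation $1$. The group $\mu_e$ acts on $G$-valued and $\fg$-valued functions of $u$ by
\[
(\zeta\cdot g)(u)=\tau(\zeta)\,g(\zeta u)\,\tau(\zeta)^{-1}.
\]
A superscript $\theta$ denotes fixed points for this action.

For $i\in\Z$, let $\fg_i\subset\fg$ be the summand on which $\tau(\zeta)$ acts by $\zeta^{-i}$. The $\theta$-fixed series are the $\sum u^iX_i$ with $X_i\in\fg_i$. By the definition of $\delta$,
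\begin{equation}\label{eq:gap}
\fg_i\ne0\text{ and }i\ne0\quad\Longrightarrow\quad|i|/e\ge\delta.
\end{equation}
The modules $\fg_{pi}$ and $\fg_i$ have the same rank, and $p\delta>h$. Hence
\begin{equation}\label{eq:nonres}
\fg_i\neq0\text{ and }0<i\le eh\quad\Longrightarrow\quad p\nmid i.
\end{equation}

Let $\Gr\to\Spec\cO[s]$ be the ind-projective Beilinson--Drinfeld Grassmannian of $G$-torsors on the $u$-line which are trivialized away from the divisor $v=s^e$. Let $\mathfrak S_R$ be the $(v-s^e)$-adic completion of $R[u]$. \'Etale locally, an $R$-point of $\Gr$ is a coset $[g]=G(\mathfrak S_R)g$ with $g\in G(\mathfrak S_R[1/(v-s^e)])$. We call a function \emph{regular} if it lies in $\mathfrak S_R$.

Over a field in which $s=0$, we recover the affine Grassmannian in the variable $u$. Where $s$ is invertible, $\Gr$ is the product of the affine Grassmannians at the $e$ points $u=\zeta s$. These factors are permuted simply transitively by $\mu_e$. So there the closed subfunctor $\Gr^\theta$ is identified with the factor at $u=s$.

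\subsection{The universal model}

Let $\cP\subset\Gr^\theta[1/s]$ be the orbit of $[(u-s)^\lambda]$, in the factor at $u=s$, under right multiplication by the constant group $G$. It is a partial flag variety over $\cO[s^{\pm1}]$. Let $d_\lambda$ be its relative dimension.

\begin{defn}\label{defn:model}
The \emph{universal model} $\cM$ is the closure of $\cP$ in $\Gr^\theta$. Its \emph{central fiber} $\cM_0$ is the fiber over $\varpi=s=0$. The \emph{local model} $M=M(\lambda,\tau)$ is the closure of the generic fiber of $\cP$ at $s=\pi$ in the $\cO$-ind-scheme $\Gr^\theta|_{s=\pi}$. We write $M^{\le}\supset M$ for the closure of the whole Schubert cell of type $\lambda$ in that generic fiber.
\end{defn}

Both $M$ and $M^{\le}$ are integral, flat and projective over $\cO$. The scheme $M^{\le}$ is a local model of the kind introduced in \cite{PZ}.

\begin{lemma}\label{lem:conditions}
The following hold.
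\begin{enumerate}
\item On $\cM$ and on $M^{\le}$, the operators $(v-s^e)^h\Ad(g)^{\pm1}$ are regular.
\item On $\cM$, the element $(v-s^e)\frac{dg}{du}g^{-1}$ is regular.
\item On $\cM$, the $\mu_e$-invariants in the fiber of the adjoint bundle at $u=0$ have the same rank as $\fg_0$.
\item The map from $M^{\le}$ to the Grassmannian of $G^{\mathrm{ab}}$ factors through a section over $\cO$.
\end{enumerate}
\end{lemma}

\begin{proof}
These are closed conditions, and (3) is also open. They hold on $\cP$, respectively on the Schubert cell, by inspection.
\end{proof}

\subsection{The central fiber}

Work over $\Fbar$ with $s=0$. For a cocharacter $\kappa$ of $G$, let $\fg(m)$ be the subspace on which $\kappa$ has weight $-m$. The Schubert cell through $[u^\kappa]$ has tangent space
\begin{equation}\label{eq:tangent}
\bigoplus_{m>0}\ \bigoplus_{0\le i<m}u^i\fg(m)
\end{equation}
at that point, where $X$ corresponds to $[u^\kappa(1+\eps X)]$. The \emph{loop rotation} $g(u)\mapsto g(ru)$ contracts the cell onto the orbit $[u^\kappa]G$ as $r\to0$. The fiber over $[u^\kappa]$ is an affine space, whose tangent space is the part of \eqref{eq:tangent} with $i>0$.

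\begin{lemma}\label{lem:rotation}
\begin{enumerate}
\item A point of $\Gr^\theta(\Fbar)$ fixed by loop rotation is of the form $[u^\kappa]$, with $\kappa$ a cocharacter of $G_0$.
\item If $[g]\in M^{\le}(\Fbar)$ and $\partial g\,g^{-1}$ is regular, then $[g]$ is fixed by loop rotation.
\item An $E'$-point $[g]$ of the Schubert cell of type $\lambda$ at $s=\pi$ lies in $M$ if and only if $(v+p)\,\partial g\,g^{-1}$ is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The cocharacters representing a given fixed point form a torsor under a smooth connected unipotent group. The group $\mu_e$ acts compatibly on this torsor. It has a fixed point because $p\nmid e$.

(2) The hypothesis says that the vector field generating loop rotation vanishes at $[g]$. Let $[u^\kappa]$ be the limit of $[g]$, with $\kappa$ as in (1). The $\theta$-fixed part of the fiber over $[u^\kappa]$ is smooth, affine and contracted to a point. It is therefore equivariantly isomorphic to its tangent space. By Lemma \ref{lem:conditions}(1), only $m\le eh$ occur in \eqref{eq:tangent}. So the weights $i$ of this tangent space are prime to $p$, by \eqref{eq:nonres}. The vector field thus vanishes only at the origin.

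(3) The condition says that the vector field generating rotation about $u=\pi$ vanishes at $[g]$. In characteristic zero its zero locus on the cell is the orbit $[(u-\pi)^\lambda]G$.
\end{proof}

\begin{prop}\label{prop:dim}
The dimension of $\cM_0$ is at most the number of positive roots of $G$. In particular $\dim\cM_0\le d_\lambda$ if $\lambda$ is regular.
\end{prop}

\begin{proof}
Let $Z$ be the intersection of $\cM_{0,\Fbar}$ with a Schubert cell. It is closed in the cell and stable under loop rotation. So each of its irreducible components contains a point $[u^\kappa]$, with $\kappa$ a cocharacter of $G_0$. It suffices to bound the tangent space of $Z$ at such a point.

Put $\fg(m)_i=\fg(m)\cap\fg_i$. For $X\in\fg(m)_i$ and $g=u^\kappa(1+\eps u^iX)$, the coefficient of $\eps$ in $v\frac{dg}{du}g^{-1}$ is $i\,u^{e+i-m-1}X$. By Lemma \ref{lem:conditions}(2) and \eqref{eq:nonres}, the tangent space involves only the summands $u^i\fg(m)_i$ of \eqref{eq:tangent} with $i=0$ or $m-e<i<m$. The integers in the second range represent each class modulo $e$ once, except the class of $m$. So the tangent space has dimension at most
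\begin{equation}\label{eq:count}
\sum_{m>0}\big(\dim\fg(m)_0+\dim\fg(m)-\dim\fg(m)_m\big).
\end{equation}

The adjoint bundle at $[u^\kappa]$ is the lattice $\bigoplus_mu^m\fg(m)[\![u]\!]$. By Lemma \ref{lem:conditions}(3), the spaces $\bigoplus_{m\in\Z}\fg(m)_m$ and $\bigoplus_{m\in\Z}\fg(m)_0$ have the same dimension. They are the Lie algebras of the centralizers of $\tau\kappa^{-1}|_{\mu_e}$ and of $\tau$. Both centralizers have reductive identity component and contain $\kappa$. Hence in each sum the terms $m$ and $-m$ have equal dimension. The terms $m=0$ of the two sums coincide, so
\[
\sum_{m>0}\dim\fg(m)_m=\sum_{m>0}\dim\fg(m)_0 .
\]
Thus \eqref{eq:count} equals $\sum_{m>0}\dim\fg(m)$, which is at most the number of positive roots.
\end{proof}

\subsection{Unibranch points}

\begin{thm}\label{thm:unibranch}
Assume that $\dim\cM_0\le d_\lambda$. If $x\in M(\F)$ is fixed by loop rotation, then $\widehat\cO_{M,x}$ is a domain.
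\end{thm}

\begin{proof}
We may enlarge $\cO$. By Lemma \ref{lem:rotation}(1) we can then write $x=[u^\kappa]$, with $\kappa$ a cocharacter of $G_0$ defined over $\cO$. Put $d=d_\lambda$.

\emph{Step 1: a graded chart.} Let $U\subset\Gr$ be the locus of points having a representative $g\in G(R[u,(v-s^e)^{-1}])$ such that $gu^{-\kappa}$ lies in $G(R[\![u^{-1}]\!])$ and has constant term $1$. Such a representative is unique. It exists exactly when the $G$-torsor on $\mathbb P^1$ obtained by gluing along $u^\kappa$ at infinity is trivial on geometric fibers. So $U$ is open, and it contains $x$.

Fix a faithful representation of $G$. On $\cM\cap U$, the matrices $(v-s^e)^ng^{\pm1}$ are polynomials of bounded degree for some fixed $n$. Hence $\cM\cap U=\Spec B$ is affine, and $B$ is generated over $\cO[s]$ by finitely many coefficients of $gu^{-\kappa}$.

The action $r\cdot(s,g(u))=(rs,\,g(u/r)\kappa(r))$ of $\mathbb G_m$ preserves $\cP$, $\cM$ and $U$. It grades $B$ so that $s$ has degree $1$ and the coefficient of $u^{-i}$ in $gu^{-\kappa}$ has degree $i$. Thus $B=\bigoplus_{i\ge0}B_i$ with $B_0=\cO$, and $x$ is the closed point of the vertex.

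The scheme $V=\Spec B/(s-1)$ is open in the flag variety $\cP|_{s=1}$ over $\cO$. Let $B'=\cO(M\cap U)$, which is the maximal $\cO$-flat quotient of $B/(s-\pi)$. The action of $r=\pi$ gives an isomorphism
\begin{equation}\label{eq:scale}
B'[1/p]\xrightarrow{\ \sim\ }\cO(V_E),\qquad f\longmapsto\pi^if|_V\quad(f\in B_i).
\end{equation}
In particular $V_E$ is nonempty, so it is smooth and irreducible of dimension $d$.

\emph{Step 2: a finite map.} The graded ring $B/(\varpi,s)$ has dimension at most $d$. So there are homogeneous $f_1,\dots,f_d\in B$ of positive degree such that $B/(\varpi,s,f_1,\dots,f_d)$ has finite length. Each $B_i$ is a finite $\cO$-module. By Nakayama's lemma, $B/(s,f_1,\dots,f_d)$ vanishes in large degrees. Therefore $B$ is finite over $\cO[s,f_1,\dots,f_d]$.

It follows that $f:V\to\mathbb A^d_\cO$ is finite. Its generic fiber is a finite map between smooth irreducible varieties of dimension $d$, so it is flat and surjective. Since $f$ is closed, it is surjective. Thus $V_\F$ is a nonempty open subset of a flag variety, and $\cO(V)/\varpi$ is a domain. The $p$-adic completion $\cO(V)^\wedge$ is flat over $\cO$ and separated, so it is a domain too.

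\emph{Step 3: an embedding.} Let $y=(y_1,\dots,y_d)$ be variables, and map $y_j$ to $f_j$. Then $B'$ is finite over $\cO[y]$, and $x$ is its only point above $(\varpi,y)$. Hence $\widehat\cO_{M,x}=B'\otimes_{\cO[y]}\cO[\![y]\!]$. The substitution $y_j\mapsto\pi^{\deg f_j}y_j$ defines an injection
\[
\cO[\![y]\!][1/p]\hookrightarrow E\langle y\rangle
\]
into the Tate algebra, compatibly with \eqref{eq:scale}. Tensoring with the flat $E[y]$-algebra $B'[1/p]$, we get
\[
\widehat\cO_{M,x}[1/p]\hookrightarrow\cO(V_E)\otimes_{E[y]}E\langle y\rangle=\cO(V)^\wedge[1/p].
\]
The target is a domain, and $\widehat\cO_{M,x}$ is flat over $\cO$.
\end{proof}

\section{Breuil--Kisin modules with \texorpdfstring{$H$}{H}-structure}\label{sec:BK}

Fix $\rhobar$ with $R_\rhobar^{\lambda,\tau}\neq0$. All representations below have the same projection to $\Gamma$ as $\rhobar$.

\subsection{Framed modules}

Let $C^\flat$ be the tilt of the completion of $\overline\Q_p$. Choose a compatible system $\pi^\flat$ of $p$-power roots of $\pi$, and put $u=[\pi^\flat]\in A_{\mathrm{inf}}$. Let $\mu=[\zeta^\flat]-1$, where $\zeta^\flat$ generates $\Z_p(1)$.

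The stabilizer $G_\infty\subset G_{\Qp}$ of $v$ is the Galois group of $K_\infty=\bigcup_nK_n$, where $K_n=\Qp((-p)^{1/p^n})$. It is also the absolute Galois group of $\F_p(\!(v)\!)$. It acts on $u$ through the cocycle $\chi(\sigma)=\sigma(\pi)/\pi$, which takes values in $\mu_e(W(\Fbar))$. We have $G_{\Qp}=G_LG_\infty$, and we put $G_{L_\infty}=G_L\cap G_\infty$.

\begin{lemma}\label{lem:conj}
Two homomorphisms $\mu_e\to H_{\cO'}$ which are $G(\overline\Q_p)$-conjugate are $G(\overline\Z_p)$-conjugate.
\end{lemma}

\begin{proof}
By the Cartan decomposition, we may assume that they differ by conjugation by $\kappa(z)$, for a cocharacter $\kappa$ and some $0<|z|<1$. Their reductions then lie in the two opposite parabolic subgroups of $H$ defined by $\kappa$, and have the same projection to $Z_H(\kappa)$. As $p\nmid e$, each reduction is conjugate to that projection under a unipotent subgroup of $G$. For the same reason, two homomorphisms with the same reduction are conjugate under the congruence subgroup of $G$.
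\end{proof}

Let $\mathrm{Fr}\in G_\infty$ be an arithmetic Frobenius element fixing $u$. Consider the Weil--Deligne representation of any lift of type $(\lambda,\tau)$. Lemma \ref{lem:conj} provides, after enlarging $\cO$, an element $w\in H(\cO)$ with $w\tau^pw^{-1}=\tau$ and with the same image in $\Gamma$ as $\rhobar(\mathrm{Fr})^{-1}$.

A \emph{coefficient ring} is a complete local Noetherian $\cO$-algebra $\Lambda$ with finite residue field $\F'\subset\Fbar$. Put $W_\Lambda=\varprojlim_n W(C^\flat)\otimes_{\Z_p}\Lambda/\mathfrak m^n$, and define $W_\Lambda^+$ in the same way using $A_{\mathrm{inf}}$. The connected components of $\Spec W_\Lambda$ are indexed by the embeddings $\F'\to\Fbar$. We call the component of the inclusion \emph{distinguished}. The Frobenius $\varphi$ is $\Lambda$-linear and sends $u$ to $u^p$. The operator $\Phi=\Ad(w)\circ\varphi$ preserves $\theta$-fixed loops.

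\begin{defn}
A \emph{framed module} over $\Lambda$ is a pair $(A,Y)$ such that:
\begin{itemize}
\item $A\in G(\Lambda[\![u]\!][1/(v+p)])^\theta$ and $[A]\in M^{\le}(\Lambda)$;
\item $Y\in H(W_\Lambda)$ satisfies $Y=Aw\,\varphi(Y)$, and lies in $G$ on the distinguished component.
\end{itemize}
The group $\cK(\Lambda)=G(\Lambda[\![u]\!])^\theta$ acts by $b\cdot(A,Y)=(bA\Phi(b)^{-1},bY)$. Pairs in the same orbit are \emph{isomorphic}.
\end{defn}

A framed module defines a continuous homomorphism
\[
\rho_{A,Y}:G_\infty\to H(\Lambda),\qquad\sigma\mapsto Y^{-1}\tau(\chi(\sigma))\,\sigma(Y),
\]
which depends only on its isomorphism class. Indeed, the right side is fixed by $\varphi$, because $A$ is $\theta$-fixed and $\varphi(\chi(\sigma))=\chi(\sigma)^p$. If $\Lambda$ is finite and killed by $p$, then $Y$ is defined over $\F_p(\!(v)\!)^{\mathrm{sep}}\otimes\Lambda$, since it trivializes an \'etale $\varphi$-module.

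\begin{defn}
A \emph{crystalline extension} of $(A,Y)$ is a continuous homomorphism $\rho:G_{\Qp}\to H(\Lambda)$ extending $\rho_{A,Y}$ such that, for all $\sigma\in G_L$, the element
\[
X_\sigma=Y\rho(\sigma)\sigma(Y)^{-1}
\]
lies in $H(W_\Lambda^+)$ and is congruent to $1$ modulo $u\varphi^{-1}(\mu)$.
\end{defn}

This notion is invariant under isomorphism, since $\sigma(u)\equiv u$ modulo $u\mu$ for $\sigma\in G_L$.

Suppose that $\Lambda=\cO'$. By $u$-adic approximation, there is a unique $N\in u\,\fg_{E'}[\![u]\!]$ with
\begin{equation}\label{eq:N}
N=\partial A\,A^{-1}+p\Ad(A)\Phi(N).
\end{equation}
It is $\theta$-fixed by uniqueness. We say that $A$ satisfies the \emph{monodromy condition} if $N$ extends meromorphically to the open unit disc, with at most simple poles at the zeros of the $\varphi^i(v+p)$ for $i\ge0$ and no other poles. We call $A$ \emph{crystalline of type $\lambda$} if moreover the generic point of $[A]$ lies in the Schubert cell of type $\lambda$.

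\subsection{Potentially crystalline representations}

We use the following results. Let $k_L$ be the residue field of $L$.
\begin{enumerate}
\item[(K1)] There is a tensor functor $T\mapsto\fM(T)\subset T\otimes W(C^\flat)$ from lattices in crystalline representations of $G_L$ to finite free $W(k_L)[\![u]\!]$-modules with an isomorphism $\varphi^*\fM[\frac1{v+p}]\cong\fM[\frac1{v+p}]$. It is exact away from the closed point. The module $\fM(T)$ is the only lattice of this kind in the \'etale $\varphi$-module of $T|_{G_{L_\infty}}$. One has $(\fM/u)[1/p]=D_{\mathrm{cris}}$, and the relative position of $\varphi^*\fM$ and $\fM$ at $v=-p$ gives the Hodge filtration. See \cite[\S2.1]{Kis06} and \cite[Theorem 3.3.2]{KP}.
\item[(K2)] Restriction to $G_{L_\infty}$ is fully faithful on crystalline representations. The rational representation attached to a module $\fM$ as above lies in the essential image if and only if the Frobenius-compatible connection on $\fM$ has the pole behavior just described. See \cite[Corollaries 1.3.15 and 2.1.14]{Kis06} and \cite[Theorem 7.1.1]{LLHLM}. In our coordinates this connection is $\partial-N$.
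\item[(K3)] For $\sigma\in G_L$ one has $(\sigma-1)\fM(T)\subset\fM(T)\otimes u\varphi^{-1}(\mu)A_{\mathrm{inf}}$. See \cite[Theorem 4.10]{GLS} and, for this formulation, \cite[\S2.1]{Bar20}.
\end{enumerate}

\begin{prop}\label{prop:kisin}
\begin{enumerate}
\item Let $\rho:G_{\Qp}\to H(\cO')$ be potentially crystalline of type $(\lambda,\tau)$. After enlarging $\cO'$, there is a framed module $(A,Y)$ with $\rho_{A,Y}=\rho|_{G_\infty}$, unique up to isomorphism. Here $A$ is crystalline of type $\lambda$, and $\rho$ is a crystalline extension of $(A,Y)$.
\item Let $(A,Y)$ be a framed module over $\cO'$ with $A$ crystalline of type $\lambda$. Then $\rho_{A,Y}$ extends to a potentially crystalline representation $G_{\Qp}\to H(E')$ of type $(\lambda,\tau)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Apply (K1) to the composites of $\rho$ with the representations of $H$ on finite free $\cO$-modules. By uniqueness, $G_\infty/G_{L_\infty}=\mathrm{Gal}(L/\Qp)$ acts semilinearly on the resulting modules. Unramified descent turns them into $\mu_e$-equivariant $\cO'[\![u]\!]$-modules. By Tannakian duality we get an equivariant $H$-torsor on the punctured spectrum of $\cO'[\![u]\!]$. It extends uniquely over the closed point, because $\GL_n/H$ is affine for any embedding $H\subset\GL_n$; see \cite[Th\'eor\`eme 6.13]{CTS}.

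Enlarge $\cO'$ and trivialize the torsor. The inclusions $\fM(T)\subset T\otimes W(C^\flat)$ are then given by an element $Y^{-1}\in H(W_{\cO'})$, which we may take in $G$ on the distinguished component. The kernel of $H(\cO'[\![u]\!])\to H(\cO')$ is a pro-$p$ group. So we may also assume that $\mu_e$ acts through a constant homomorphism. By (K1) this homomorphism is $G(\overline\Q_p)$-conjugate to $\tau$, and by Lemma \ref{lem:conj} we may take it equal to $\tau$.

The Frobenius is now given by a matrix $F$ with $Y=F\varphi(Y)$ and $\tau(\zeta)F(\zeta u)=F(u)\tau(\zeta)^p$. Since $\rho(\mathrm{Fr})=Y^{-1}\mathrm{Fr}(Y)$, the images of $F$ and $w$ in $\Gamma$ agree. Put $A=Fw^{-1}$. The remaining assertions follow from (K1)--(K3).

(2) By (K2) and Tannakian duality, $\rho_{A,Y}|_{G_{L_\infty}}$ extends uniquely to a crystalline representation $G_L\to H(E')$. Uniqueness shows that this extension is equivariant for conjugation by $G_\infty$. It therefore glues with $\rho_{A,Y}$ to a representation of $G_LG_\infty$. Its type is read off from (K1).
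\end{proof}

\subsection{Modules in characteristic \texorpdfstring{$p$}{p}}\label{sec:residual}

\begin{prop}\label{prop:variety}
Up to isomorphism over $\Fbar$, at most $c$ framed modules over finite fields give rise to $\rhobar|_{G_\infty}$.
\end{prop}

\begin{proof}
Let $(A_1,Y_1)$ and $(A_2,Y_2)$ be two such modules over $\F'$. The element $b=Y_2Y_1^{-1}$ satisfies $\Ad(\tau(\chi(\sigma)))\sigma(b)=b$ for $\sigma\in G_\infty$. Hence $b\in G(\F'(\!(u)\!))^\theta$, and $\Phi(b)=A_2^{-1}bA_1$. If $\Ad(b)$ has pole order $q$, then $pq\le q+2h$. So $q<2\delta$.

Let $G^*$ be the tamely ramified form of $G$ over $\Fbar(\!(v)\!)$ whose group of points is $G(\Fbar(\!(u)\!))^\theta$. By Lemma \ref{lem:conditions}(4), the valuation of the image of $b$ in $G^{\mathrm{ab}}$ is killed by $1-pw$, so it is zero. Thus the Kottwitz invariant of $b$, which lies in $\pi_1(G)_{I_{\Qp}}$, is torsion. This invariant is a homomorphism. So it suffices to prove that $b\in\cK(\F')$ when the invariant vanishes.

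We use tame descent for buildings; see \cite{KaP}. The enlarged building of $G^*$ is the $\theta$-fixed part of that of $G$ over $\Fbar(\!(u)\!)$. It contains the standard hyperspecial point $o$, whose Moy--Prasad filtration is the $u$-adic one. Choose an apartment of $G^*$ containing $o$ and $bo$, and let $\psi$ be an affine root. By \eqref{eq:gap}, each of $\psi(o)$ and $\psi(bo)$ is either zero or at least $\delta$ in absolute value. The gradient of $\psi$ is the restriction of a root of $G$, so $|\psi(o)-\psi(bo)|\le q<2\delta$.

Hence no wall strictly separates $o$ from $bo$, and the two points lie in one closed alcove. A closed alcove is a fundamental domain for the kernel of the Kottwitz homomorphism. So $bo=o$, that is, $b\in\cK(\F')$.
\end{proof}

\begin{prop}\label{prop:tame}
Let $(A,Y)$ be a framed module over $\F'$. If $\rho_{A,Y}$ is tame, then $[A]$ is fixed by loop rotation.
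\end{prop}

\begin{proof}
Wild inertia fixes $Y$. So on each component, $Y$ is defined over the tame closure of $\F_p(\!(v)\!)$. The derivation $\partial$ extends to this field, preserves its valuation ring, and kills the image of $\varphi$. Therefore $\partial A\,A^{-1}=\partial Y\,Y^{-1}$.

Let $q$ be the largest pole order of $\Ad(Y)$ on any component. From $\varphi(Y)=w^{-1}A^{-1}Y$ we get $pq\le q+h$, so $q<\delta$. On the distinguished component, write $Y=k_1v^\nu k_2$ with $k_1,k_2$ integral and $\nu$ a cocharacter with coefficients in $\Z_{(p)}$. Then
\[
\partial Y\,Y^{-1}=\partial k_1\,k_1^{-1}+\Ad(k_1)\,d\nu(1)+\Ad(k_1v^\nu)(\partial k_2\,k_2^{-1})
\]
has pole order at most $q$. Since $\partial A\,A^{-1}$ is $\theta$-fixed, \eqref{eq:gap} shows that it is regular. Now apply Lemma \ref{lem:rotation}(2).
\end{proof}

\subsection{Deformations}\label{sec:defs}

Fix a framed module $\xi=(\bar A,\bar Y)$ over $\F$, and put $x=[\bar A]$. Let $\cK_1$ be the kernel of $\cK\to G_0$. A hat on a group denotes the subgroup of elements reducing to $1$. Let $S$ be the completed local ring of $G_0\times M^{\le}$ at $(1,x)$.

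The representatives of the universal point of $\widehat\cO_{M^{\le},x}$ which lift $\bar A$ form a torsor under a pro-$p$ group. So one of them is $\theta$-fixed. Multiplying it on the left by the universal element of $\widehat G_0$ gives a matrix $A_S$ over $S$. Every $\theta$-fixed lift $A$ of $\bar A$ with $[A]\in M^{\le}(\Lambda)$ is uniquely of the form
\begin{equation}\label{eq:normal}
A=k\cdot z(A_S),\qquad k\in\widehat\cK_1(\Lambda),\quad z:S\to\Lambda.
\end{equation}

\begin{prop}\label{prop:defs}
\begin{enumerate}
\item The lifts of $\xi$ modulo $\widehat\cK_1$ are represented by a power series ring $S^\square$ over $S$ in $\dim G$ variables, with universal matrix $A_S$.
\item The lifts of $\xi$ modulo $\widehat\cK$ are represented by a ring $R'$, and $S^\square$ is a power series ring over $R'$ in $\dim G_0$ variables.
\item The map from $\Spf R'$ to the functor of lifts of $\rho_{\bar A,\bar Y}$ is a closed immersion.
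\end{enumerate}
\end{prop}

\begin{proof}
(1) A nonzero element of $\operatorname{Lie}\cK_1$ has valuation $r\ge\delta$. Its image under $\Ad(\bar A)\Phi$ has valuation at least $pr-h$, which exceeds $r$ by \eqref{eq:gen}. So $1-\Ad(\bar A)\Phi$ is bijective on $\operatorname{Lie}\cK_1\otimes\F'$.

Consider a small extension of Artinian rings with kernel $J$. For $Z\in\operatorname{Lie}\cK_1\otimes J$, the element $1+Z$ acts on lifts $A$ as left multiplication by $1+Z-\Ad(\bar A)\Phi(Z)$. By \eqref{eq:normal} and induction on the length, each lift is therefore uniquely of the form $b\,z(A_S)\Phi(b)^{-1}$ with $b\in\widehat\cK_1$. For a given $A$, the lifts of $\bar Y$ form a torsor under $\widehat G$, because $\varphi-1$ is surjective on $C^\flat$ with kernel $\F_p$.

(2) The smooth formal group $\widehat G_0=\widehat\cK/\widehat\cK_1$ acts freely on $\Spf S^\square$, since $\widehat\cK$ acts freely on the element $Y$. The quotient by a free action is representable and the quotient map is a torsor; see \cite[Proposition 2.5]{KW}.

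(3) It suffices to prove injectivity on tangent spaces. Suppose that a lift $(\bar A(1+\eps X),Y)$ over $\F[\eps]$ gives the constant representation. As in Proposition \ref{prop:variety}, $Y\bar Y^{-1}=1+\eps Z$ with $Z\in\fg_\F(\!(u)\!)^\theta$, and
\begin{equation}\label{eq:XZ}
X=\Ad(\bar A)^{-1}Z-\Phi(Z).
\end{equation}

We claim that $X$ has pole order at most $h$. By Lemma \ref{lem:conditions}(1), $\ad X$ maps the lattice $\Ad(\bar A)^{-1}\fg_\F[\![u]\!]$ into $v^{-h}\fg_\F[\![u]\!]$. By the Cartan decomposition, after an integral conjugation this lattice contains a Cartan subalgebra $\mathfrak t$ and one root space from each pair $\pm\alpha$. Bracketing with $\mathfrak t$ bounds the root components of $X$, since $p$ is odd. Bracketing with the root spaces bounds $d\alpha(X_{\mathfrak t})$ for every root $\alpha$. The image of $X$ in $\operatorname{Lie}G^{\mathrm{ab}}$ is regular by Lemma \ref{lem:conditions}(4). As $p\nmid\#\pi_1(G^{\mathrm{ad}})$, the roots and the characters of $G$ span $\mathfrak t^*$. This proves the claim.

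If $Z$ had a pole of order $q>0$, then \eqref{eq:XZ} would give $pq\le q+h$. So $q<\delta$, contrary to \eqref{eq:gap}. Hence $1+\eps Z\in\widehat\cK(\F[\eps])$, and the lift is trivial.
\end{proof}

\section{Monodromy, Galois actions, and local models}\label{sec:mon}

\subsection{The monodromy condition}

We keep the notation of \S\ref{sec:defs}.

\begin{prop}\label{prop:monodromy}
There is an automorphism $\vartheta$ of $S$, congruent to the identity modulo $p$, with the following property. For $z:S\to\cO'$, the matrix $z(A_S)$ is crystalline of type $\lambda$ if and only if $z\circ\vartheta$ is a point of $G_0\times M$.
\end{prop}

\begin{proof}
\emph{Step 1: a truncated connection.} The module $\fk=\bigoplus_{i>0}u^i\fg_i$ is free over $\cO[v]$, with a homogeneous basis of valuations in $[\delta,1]$. Put $t=v/p$. Let $S\langle t\rangle$ be the $p$-adic completion of $S[t]$, and let $\fL=\fk\otimes_{\cO[v]}S\langle t\rangle$.

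Since $p\delta>h$, we have $\Phi(\fk)\subset v^h\fk$. Also $\varphi(t)=p^{p-1}t^p$. Hence the operator
\[
\Psi(\nu)=p\,\Phi\Big(\frac{\nu}{v+p}\Big)=\frac{\Phi(\nu)}{1+p^{p-1}t^p}
\]
maps $\fL$ into $p^h\fL$.

For $F\in\fL[1/(v+p)]$, let $F_+\in\fL[1/p]$ be obtained by removing, in each coordinate, the polar part at $v=-p$. Division by the monic polynomial $(1+t)^n$ shows that $F\mapsto F_+$ maps $(v+p)^{-n}\fL$ into $p^{-n}\fL$. Weierstrass division shows that it maps $\fk\otimes S[\![v]\!][1/(v+p)]$ into $\fk\otimes S[\![v]\!]\subset\fL$. Consider the equation
\begin{equation}\label{eq:nu}
\nu=\big((v+p)\,\partial A_S\,A_S^{-1}\big)_++\big((v+p)\Ad(A_S)\Psi(\nu)\big)_+ .
\end{equation}
The first term lies in $\fL$. By Lemma \ref{lem:conditions}(1), the second is a linear operator in $\nu$ mapping $\fL$ into $p^{1-h}p^h\fL=p\fL$. So \eqref{eq:nu} has a unique solution $\nu$ in $\fL[1/p]$, and it lies in $\fL$. The same holds after any specialization $z:S\to\cO'$.

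Fix such a $z$, and keep the notation $\nu$ for the specialized solution. Put $A=z(A_S)$. We claim that $A$ satisfies the monodromy condition if and only if
\begin{equation}\label{eq:nopole}
(v+p)\big(\partial A\,A^{-1}+\Ad(A)\Psi(\nu)\big)\quad\text{has no pole at }v=-p.
\end{equation}
If the monodromy condition holds, then $(v+p)N$ converges on $|v|\le|p|$. By \eqref{eq:N} it solves \eqref{eq:nu} with total polar part zero. It therefore equals $\nu$, which gives \eqref{eq:nopole}.

Conversely, if \eqref{eq:nopole} holds, then $\nu/(v+p)$ solves \eqref{eq:N}, so it equals $N$. Thus $N$ is meromorphic on $|v|\le|p|$, with at most simple poles at $v=-p$. Outside that disc $A$ is holomorphic and invertible. Iterating \eqref{eq:N} extends $N$ to the open unit disc with the required poles.

\emph{Step 2: a gauge transformation.} Identify $\fk/(v+p)^{h-1}\fk$ with $\fk'=\bigoplus_{0<i\le e(h-1)}u^i\fg_i$. The remainder of $\Psi(\nu)\in p^h\fL$ modulo $(1+t)^{h-1}$ has degree less than $h-1$ in $t$. It therefore lies in $p\fk'\otimes S$.

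For $Z\in p\fk'\otimes S$, the exponential $\gamma=\exp(Z)$ lies in $\cK_1(S)$ and is congruent to $1$ modulo $p$. We have
\[
\partial\gamma\,\gamma^{-1}=\partial Z+\sum_{i\ge1}\frac{(\ad Z)^i}{(i+1)!}\,\partial Z.
\]
By \eqref{eq:nonres}, $\partial$ is invertible on $\fk'$. The sum over $i\ge1$ is a $p$-adic contraction in $Z$, since $p$ is odd. So we can choose $Z$ such that
\[
\partial\gamma\,\gamma^{-1}\equiv\Psi(\nu)\pmod{(v+p)^{h-1}\fL[1/p]}.
\]

Now $\partial(A\gamma)(A\gamma)^{-1}=\partial A\,A^{-1}+\Ad(A)(\partial\gamma\,\gamma^{-1})$, and $(v+p)^h\Ad(A)$ is regular. So \eqref{eq:nopole} holds exactly when $(v+p)\,\partial(A\gamma)(A\gamma)^{-1}$ has no pole at $v=-p$. The points $[A]$ and $[A\gamma]$ lie in the same Schubert cell. By Lemma \ref{lem:rotation}(3), $A$ is crystalline of type $\lambda$ if and only if $[A\gamma]\in M$.

Finally, use \eqref{eq:normal} to write $A_S\gamma=k\cdot\vartheta(A_S)$, with $k\in\widehat\cK_1(S)$ and $\vartheta:S\to S$. Since $\gamma\equiv1$ modulo $p$, the map $\vartheta$ is the identity modulo $p$. It is therefore an automorphism, and it has the required property.
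\end{proof}

\subsection{Extending the Galois action}

\begin{lemma}\label{lem:rigid}
Let $(A,Y)$ be a framed module over $\F'$.
\begin{enumerate}
\item It has at most one crystalline extension, and so does its base change to $\F'[\eps]$.
\item Let $\rho$ be a crystalline extension, and let $Q\subset H_{\F'}$ be a smooth subgroup with $H/Q$ projective. If $\rho(G_\infty)\subset Q(\F')$, then $\rho(G_{\Qp})\subset Q(\F')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each assertion says that a $G_\infty$-fixed point $z_0\in\cZ(\F')$ of a smooth variety $\cZ$ is fixed by $G_{\Qp}$. We treat three cases together.
\begin{itemize}
\item For two extensions $\rho_1,\rho_2$ over $\F'$, take $\cZ=H$, $z_0=1$ and $\sigma\cdot z=\rho_1(\sigma)z\rho_2(\sigma)^{-1}$.
\item Two extensions over $\F'[\eps]$ agree modulo $\eps$, by the first case. Use the same formulas with $\cZ=1+\eps\fg$.
\item For (2), take $\cZ=H/Q$ with its base point.
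\end{itemize}
The group $H$ acts on $\cZ$, by conjugation in the first two cases.

Embed $\cZ(\F')$ in $\cZ(C^\flat\otimes\F')$ by $z\mapsto y=Y\cdot z$. Every such $y$ satisfies $y=Aw\cdot\varphi(y)$. An element $\sigma\in G_\infty$ acts by $y\mapsto\tau(\chi(\sigma))\cdot\sigma(y)$. An element $\sigma\in G_L$ acts by $y\mapsto X_{1,\sigma}\,\sigma(y)X_{2,\sigma}^{-1}$ in the first two cases, and by $y\mapsto X_\sigma\cdot\sigma(y)$ in the third.

The point $y_0$ is fixed by $G_{L_\infty}$. It is defined over $k_L[\![u]\!]\otimes\F'$; in the third case this uses projectivity. The element $\varphi^{-1}(\mu)$ has valuation $1/(p-1)$. Hence all points in the $G_L$-orbit of $y_0$ are integral, and they are congruent to $y_0$ modulo an element of valuation greater than $1/(p-1)$.

Suppose that $z_0$ is not fixed by $G_{\Qp}$. The finite subextensions of $K_\infty$ are the $K_n$, because $K_\infty$ contains no nontrivial $p$-th root of unity. So the stabilizer of $z_0$ is $G_{K_n}$ for some $n\ge1$. Let $P\subset G_L$ be the wild inertia group of $K_{n-1}$. The Kummer homomorphism $P\to\mu_p$ of $K_n/K_{n-1}$ identifies the orbit $Py_0$ with $\mu_p$, equivariantly for $G_\infty$.

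In particular, the points of $Py_0$ are defined over the tame closure of $\F_p(\!(v)\!)$. Let $r$ be the largest number such that they are all congruent to $y_0$ modulo $v^r$. Then $r\in\Z_{(p)}$ and $r>1/(p-1)$.

We claim that $r\le h/(p-1)$. We may assume $pr>h$. If $g\in G(\cO_{C^\flat}\otimes\F')$ is congruent to $1$ modulo $v^{pr}$, then $(Aw)g(Aw)^{-1}$ is congruent to $1$ modulo $v^{pr-h}$. To see this, use the Cartan decomposition of $A$ and write $g$ in the big cell. The analogous statement for $\fg$ is clear. Apply this to $g=\varphi(y)$ in the first two cases. In the third, apply it to an element $g\equiv1$ with $\varphi(y)=g\cdot\varphi(y_0)$, which exists because the orbit map is smooth. We obtain $r\ge pr-h$, as claimed.

Let $T$ be the tangent space of $\cZ$ at the reduction of $y_0$. It is a $\mu_e$-equivariant quotient of $\fg\otimes_\cO(\Fbar\otimes\F')$. A point $y\equiv y_0$ modulo $v^r$ has a leading term $\ell(y)\in v^rT$. For $\sigma\in P$, the matrices $X_\sigma$ reduce to $1$, and $\sigma$ acts trivially on the graded pieces of $\cO_{C^\flat}$. Thus $\ell(\sigma\cdot y)=\ell(\sigma\cdot y_0)+\ell(y)$.

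So $\sigma\mapsto\ell(\sigma\cdot y_0)$ induces a nonzero homomorphism $\mu_p\to v^rT$. It is equivariant for the inertia subgroup of $G_\infty$. That group acts on the source by $\omega^{1/(p-1)}$, and on the target by characters $\omega^{r-i/e}$ with $\fg_i\neq0$. Hence $r-1/(p-1)=i/e$ for some $i$ with $\fg_i\ne0$. But
\[
0<r-\frac1{p-1}\le\frac{h-1}{p-1}<\delta,
\]
which contradicts \eqref{eq:gap}.
\end{proof}

\begin{cor}\label{cor:lattice}
Let $\rho:G_{\Qp}\to H(E')$ be potentially crystalline of type $(\lambda,\tau)$. If $\rho(G_\infty)\subset H(\cO')$, then $\rho(G_{\Qp})\subset H(\cO')$.
\end{cor}

\begin{proof}
The compact image of $\rho$ fixes a rational point of the enlarged building of $G$. After enlarging $E'$, this point is a translate of the standard hyperspecial point. By the Cartan decomposition, there is then a cocharacter $\kappa$ over $\cO'$ such that $\rho_z=\kappa(z)^{-1}\rho\,\kappa(z)$ is integral for some nonzero $z\in\overline\Z_p$.

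Choose a faithful representation of $H$ in which $\kappa$ is diagonal. The entries of $\rho_z$ are $z^{n_{ij}}\rho_{ij}$ for certain integers $n_{ij}$. So we can choose $z$ with $|z|\le1$ maximal such that $\rho_z$ is integral.

Suppose that $|z|<1$. The entries with $n_{ij}>0$ reduce to zero on $G_\infty$. By maximality, they do not all reduce to zero on $G_{\Qp}$. Their vanishing defines a parabolic subgroup $Q$ of $H$ attached to $\kappa$. By Proposition \ref{prop:kisin}(1), the reduction of $\rho_z$ is a crystalline extension of a framed module. This contradicts Lemma \ref{lem:rigid}(2).
\end{proof}

\subsection{Local models for potentially crystalline deformation rings}

Each lift of $\rhobar$ of type $(\lambda,\tau)$ has a framed module, by Proposition \ref{prop:kisin}(1). Let $\Xi$ be the set of isomorphism classes over $\Fbar$ of the reductions of these modules. By Proposition \ref{prop:variety}, $\#\Xi\le c$. Enlarge $E$ so that each class has a representative over $\F$. For $\xi\in\Xi$, let $\Spec R_\xi\subset\Spec R_\rhobar^{\lambda,\tau}$ be the reduced closure of the lifts whose module reduces to $\xi$. These subschemes cover $\Spec R_\rhobar^{\lambda,\tau}$.

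\begin{thm}\label{thm:main}
Let $\xi=(\bar A,\bar Y)\in\Xi$. Put $x=[\bar A]$ and $a=\dim G_0$.
\begin{enumerate}
\item The point $x$ lies in $M$, and $R_\xi[\![t_1,\dots,t_a]\!]\cong\widehat\cO_{M,x}[\![t_1,\dots,t_{a+\dim G}]\!]$.
\item Every $\overline\Z_p$-point of $R_\xi$ is a lift of type $(\lambda,\tau)$ whose module reduces to $\xi$. In particular, the $\Spec R_\xi$ have disjoint generic fibers.
\item If $\rhobar$ is tame and $\dim\cM_0\le d_\lambda$, then $R_\xi$ is a domain. The inequality holds if $\lambda$ is regular.
\end{enumerate}
\end{thm}

\begin{proof}
Let $R'$ and $S^\square$ be as in Proposition \ref{prop:defs}. Restriction to $G_\infty$ maps $\Spf R_\xi$ to the functor of lifts of $\rhobar|_{G_\infty}$. Each of the lifts defining $R_\xi$ lands in the closed subfunctor $\Spf R'$. The kernels of these lifts have zero intersection, so we obtain a map $R'\to R_\xi$. Let $(A,Y)$ be the resulting framed module over $R_\xi$.

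We check that the universal representation is a crystalline extension of $(A,Y)$. By Chevalley's lemma, it suffices to do so over the image $\Lambda$ of $R_\xi$ in a finite product $\prod\cO'$ indexed by defining lifts. The condition is that the entries of $X_\sigma-1$ vanish in
\[
\big(W(C^\flat)/u\varphi^{-1}(\mu)A_{\mathrm{inf}}\big)\otimes_{\Z_p}\Lambda.
\]
The first factor is isomorphic to $W(C^\flat)/A_{\mathrm{inf}}$, so it is flat over $\Z_p$. We may therefore test the condition over each $\cO'$, where it holds by Proposition \ref{prop:kisin}(1).

A tangent vector of $R_\xi$ which maps to zero in $\Spf R'$ is thus a crystalline extension of $\xi\otimes\F[\eps]$. So is the constant lift of $\rhobar$. By Lemma \ref{lem:rigid}(1) they coincide. Hence $R'\to R_\xi$ is surjective, and
\[
R_\xi\otimes_{R'}S^\square\cong R_\xi[\![t_1,\dots,t_a]\!]
\]
is a reduced quotient of $S^\square$.

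Let $\Sigma$ be the set of $\overline\Z_p$-points of $S^\square$ at which $A_S$ is crystalline of type $\lambda$. By Proposition \ref{prop:kisin}(1), $\Sigma$ contains every point lying over a defining lift. Conversely, take a point of $\Sigma$. By Proposition \ref{prop:kisin}(2) and Corollary \ref{cor:lattice}, its representation of $G_\infty$ extends to an integral representation $\rho$ of type $(\lambda,\tau)$. By Proposition \ref{prop:kisin}(1), the reduction of $\rho$ is a crystalline extension of $\xi$. It equals $\rhobar$ by Lemma \ref{lem:rigid}(1). So $\Sigma$ is exactly the set of points lying over defining lifts.

The reduced closure of $\Sigma$ is therefore the spectrum of $R_\xi[\![t_1,\dots,t_a]\!]$. On the other hand, Proposition \ref{prop:monodromy} shows that $x\in M$, and that $\Sigma$ is the set of all $\overline\Z_p$-points of a quotient of $S^\square$ isomorphic to $\widehat\cO_{M,x}[\![t_1,\dots,t_{a+\dim G}]\!]$. That quotient is flat over $\cO$, and it is reduced by excellence. So its spectrum is also the reduced closure of $\Sigma$. This proves (1) and (2).

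If $\rhobar$ is tame, then $x$ is fixed by loop rotation, by Proposition \ref{prop:tame}. Part (3) now follows from (1), Theorem \ref{thm:unibranch} and Proposition \ref{prop:dim}.
\end{proof}

This proves Theorems \ref{thm:A} and \ref{thm:B}. Formation of $R_\rhobar^{\lambda,\tau}$ commutes with extension of coefficients. So the bound on the number of minimal primes also holds before enlarging $E$.

\subsection{Other base fields and irregular weights}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Let $n=[K:\Qp]$ and $H=G^n\rtimes S_n$. Induction gives a tame representation $\Ind\rhobar:G_{\Qp}\to H(\F)$. By Shapiro's lemma, every lift of it is uniquely the conjugate of an induced lift by an element of $\{1\}\times\widehat G^{n-1}$. Induction is compatible with Hodge types and with Weil--Deligne representations. So $R_{\Ind\rhobar}^{\lambda,\Ind\tau}$ is a power series ring over $R_\rhobar^{\lambda,\tau}$. The group $\pi_1(G^n)_{I_{\Qp}}$ is a sum of copies of $\pi_1(G)$, hence torsion-free. Theorem \ref{thm:B} therefore applies.

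In case (1), $e_K<p$, so $K$ is tame. The induced type has $\delta=1/e_K$.

In case (2), put $m=h+1$. By \cite[Example 2.4.1]{LLHLM}, each nontrivial character in the adjoint of the induced type is $\omega^r$ with
\[
r=\frac1{p^f-1}\sum_{j=0}^{f-1}c_jp^j,\qquad m<|c_j|<p-m,
\]
for some $f$. The triangle inequality gives $\frac m{p-1}\le|r|\le1-\frac m{p-1}$. Hence $(p-1)\delta\ge m>h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
We may assume that $\mu_e\subset F$ and $e\mid N$. Definition \ref{defn:model} then gives an integral scheme $\cM$, projective over $\cO_F[1/N][s]$. Its formation commutes with flat base change to $\cO$. The divisor $s=0$ is projective over $\cO_F[1/N]$, and its generic fiber has dimension $d_\lambda$. So all but finitely many of its closed fibers have dimension $d_\lambda$. Since $\delta\ge1/e$, the standing assumptions of \S\ref{sec:not} on $p$ hold for all large $p$. Now apply Theorem \ref{thm:main}(3).
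\end{proof}

\appendix

\section{Two examples}\label{app}

Let $\mathrm{cyc}$ be the cyclotomic character of $G_{\Qp}$, and let $\psi$ be the Teichm\"uller lift of its reduction. Let $\mathrm{ur}(\alpha)$ be the unramified character with Frobenius eigenvalue $\alpha\in\cO^\times$.

We use the following observation. Suppose that a character occurs with multiplicity one in $\tau$, in some representation of $H$. The eigenvalue of a fixed Frobenius element on the corresponding line of the Weil--Deligne representation is a unit of $R_\rhobar^{\lambda,\tau}[1/p]$, by \cite[Theorem 2.5.5]{Kis08}. By weak admissibility, its slope lies between the extreme Hodge--Tate weights. After multiplying it or its inverse by a power of $p$, we get a function bounded by $1$ which is a unit at the points of a chosen extreme slope. Such a function lies in the normalization of $R_\rhobar^{\lambda,\tau}$, by \cite[Proposition 7.3.6]{dJ}. If the ring is a domain, its normalization is local. The function then has the same residue at all $\cO$-points.

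\subsection{Equality in the genericity condition}
Let $H=\GL_2$, $1\le h\le(p-1)/2$ and $\tau=\psi^h\oplus1$. Then $h=(p-1)\delta(\tau)$. Choose $\alpha,\beta$ distinct modulo $\varpi$. The representations
\[
\psi^h\mathrm{ur}(\alpha)\oplus\mathrm{cyc}^h\mathrm{ur}(\beta)\qquad\text{and}\qquad\mathrm{cyc}^h\mathrm{ur}(\alpha)\oplus\psi^h\mathrm{ur}(\beta)
\]
have the same type and the same tame reduction. On the $\psi^h$-line, their Frobenius eigenvalues have the extreme slope $0$ and different residues. So the deformation ring is not a domain.

\subsection{Torsion in the fundamental group}
Let $H=\mathrm{PGL}_2$, $p>4h+1$ and $b=(p-1)/2-h$. The type $\tau=\mathrm{diag}(\psi^b,1)$ has $(p-1)\delta(\tau)=b>h$. Choose $\alpha$ with $\alpha^2\not\equiv1$ modulo $\varpi$, and consider the two representations
\[
\mathrm{diag}\big(\psi^b\mathrm{cyc}^h\mathrm{ur}(\alpha)^{\pm1},1\big).
\]
They have the same type. Their reductions are conjugate by the Weyl element, because $\psi^{b+h}$ is quadratic. On the $\psi^b$-line of the adjoint representation, their Frobenius eigenvalues have the same extreme slope and different normalized residues. So the deformation ring has at least two minimal primes, and exactly $c=2$ by Theorem \ref{thm:B}.

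\end{document}
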